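\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\floor}[1]{\lfloor#1\rfloor}
\DeclareMathOperator{\rk}{rk}

\title{Measure rigidity for real and alternate base expansions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Furstenberg's conjecture predicts that the Lebesgue measure is the only non-atomic probability measure invariant under multiplication modulo $1$ by two multiplicatively independent integers. We prove the corresponding statement for all the other pairs of multiplicatively independent real bases: if $\beta,\gamma>1$ are not both integers, then a non-atomic probability measure invariant under the greedy transformations $T_\beta$ and $T_\gamma$ is the R\'enyi--Parry measure of both. No assumption is made on the entropy of the measure or on the arithmetic nature of the bases. The result extends to two alternate bases with multiplicatively independent products, unless the associated transformations commute. In that case both products are integers and the problem is equivalent to Furstenberg's conjecture. We also show that every infinite common invariant set is dense.
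\end{abstract}

\maketitle

\section{Introduction}

The greedy expansion of a number $x\in[0,1)$ in a real base $\beta>1$ is read off from its orbit under the map $T_\beta\colon x\mapsto\beta x-\floor{\beta x}$. By the works of R\'enyi~\cite{Re} and Parry~\cite{Pa}, this map preserves a unique absolutely continuous probability measure $\mu_\beta$. It also preserves a great many singular measures, and a basic question is whether these can be invariant in a second base $\gamma$ as well. Suppose that $\beta$ and $\gamma$ are \emph{multiplicatively independent}, that is, $\log\beta/\log\gamma\notin\Q$. For integer bases, Furstenberg~\cite{Fu} proved that every infinite common invariant set is dense, and his conjecture asserts that the only non-atomic common invariant probability measure is the Lebesgue measure. Rudolph~\cite{Ru} and Johnson~\cite{Jo} confirmed this for jointly ergodic measures of positive entropy. The case of zero entropy is open.

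For non-integer bases, Bertrand-Mathis~\cite{BM} studied common invariant measures for certain Pisot pairs under Bernoulli-type assumptions. Hochman and Shmerkin~\cite[Corollary~1.11]{HS} proved that if $\beta$ is a Pisot number and all $T_\gamma$-ergodic components of a common invariant measure have positive entropy, then this measure equals $\mu_\beta$ and $\mu_\gamma$. The pairs with $\mu_\beta=\mu_\gamma$ are known~\cite{BY,HW}. Recently, Zhao~\cite{Zh} obtained classifications without any entropy assumption for irrational $\beta$ in two families, namely $\gamma=a\beta+c$ with $a,c\in\Q$ and $a+c\ne1$, and $\gamma=\beta^2$, and asked what happens for general independent bases. In another direction, Charlier, Cisternino and Dajani~\cite{CCD} developed the ergodic theory of alternate bases $(\beta_0,\ldots,\beta_{p-1})$, whose dynamics is governed by the composition $T_{\beta_{p-1}}\circ\cdots\circ T_{\beta_0}$. Coincidences between the absolutely continuous invariant measures of such compositions are studied in~\cite{DL}.

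In this paper, we solve the problem for every multiplicatively independent pair of real bases which are not both integers: \emph{a non-atomic probability measure invariant under $T_\beta$ and $T_\gamma$ is equal to both $\mu_\beta$ and $\mu_\gamma$}. The same holds for two alternate bases with independent products, provided that the two compositions do not commute (Theorem~\ref{Thm:Main}). The commuting case is equivalent to Furstenberg's conjecture, on which we make no progress. The main difficulty lies in the measures of zero entropy. As in~\cite{Zh}, the starting point is that the two orders of composition differ by translations, but our use of this fact is different. We show that these translations generate entropy, unless the bases are algebraic integers of a very special kind, and that in the remaining case they must vanish.

The paper is organized as follows. Section~\ref{Sec:Prelim} gathers the background on greedy maps, entropy and lattices. In Section~\ref{Sec:Positive}, we exclude intermediate entropies by means of a theorem of Orponen and Shmerkin, and we deduce that infinite common invariant sets are dense. In Section~\ref{Sec:Zero}, we prove that a non-atomic common invariant measure of zero entropy can exist only if the bases are algebraic integers with no other conjugate outside the closed unit disk. Transcendental bases are excluded with the help of the geometry of numbers and of the solution of Bourgain's slicing problem. In Section~\ref{Sec:Commutation}, we show that the two maps then commute, and we describe commuting pairs. Section~\ref{Sec:Classification} contains the classification and its consequences.

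\section{Preliminaries}
\label{Sec:Prelim}

\subsection{Greedy maps}

Let $\beta>1$ and let $A=\{a_0<a_1<\cdots<a_q\}\subset[0,\beta)$ be such that $a_0=0$, $a_1=1$ and $a_{i+1}-a_i\le1$ for $0\le i\le q$, where $a_{q+1}=\beta$. The \emph{greedy map} of \emph{slope} $\beta$ and \emph{digit set} $A$ is
\[
S\colon[0,1)\to[0,1),\quad x\mapsto\beta x-a(x),
\]
where $a(x)$ is the largest element of $A$ not exceeding $\beta x$. Its \emph{branches} are the half-open intervals on which $a$ is constant. Each of them is mapped affinely onto an interval $[0,l)$, and the first one onto $[0,1)$. In particular, $S$ is right-continuous, vanishes at its discontinuities and has positive left limits. A composition of greedy maps is a greedy map; see~\cite[Section~4.1]{CCD}. Thus, for an alternate base $(\beta_0,\ldots,\beta_{p-1})$, the composition $T_{\beta_{p-1}}\circ\cdots\circ T_{\beta_0}$ is a greedy map of slope $\beta_{p-1}\cdots\beta_0$. By~\cite[Theorem~4]{LY}, a greedy map $S$ has a unique absolutely continuous invariant probability measure $\mu_S$, and its density is non-increasing.

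The branches of $S^n$ are called the \emph{cylinders of order $n$}, and $I_n(x)$ denotes the one containing $x$. They have length at most $\beta^{-n}$.

\begin{lemma}
\label{Lem:Cylinders}
There are $O(\beta^n)$ cylinders of order $n$, and an interval of length $\beta^{-n}$ meets $O(n)$ of them.
\end{lemma}

\begin{proof}
The images under $S^j$ of the cylinders of order $j$ are intervals $[0,l)$ of total length $\beta^j$. A cylinder is subdivided at the next step only if $l>1/\beta$, so at most $|A|\beta^{j+1}$ new cylinders appear. Now cut an interval $[x,x+\beta^{-n})$ by the cylinders of order $j<n$. Except for the first one, the pieces are mapped by $S^j$ onto intervals $[0,l)$ with $l\le1/\beta$. Hence only the first piece can be subdivided at the next step.
\end{proof}

\emph{Throughout the paper, $S$ and $T$ are greedy maps with multiplicatively independent slopes $\beta$ and $\gamma$.} A \emph{word} of \emph{type} $(m,n)$ is a composition of $m$ copies of $S$ and $n$ copies of $T$, in any order. It is a greedy map whose slope belongs to $\Pi=\{\beta^m\gamma^n\colon m,n\in\N\}$, unless it is the identity. When $\Pi$ is listed in increasing order, the ratio of consecutive terms tends to $1$~\cite{Fu}. Therefore, for every sequence of positive numbers $\varepsilon_j\to0$, the union of the sets $\varepsilon_j\Pi$ is dense in $(0,\infty)$.

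\subsection{Entropy and dimension}

We refer to~\cite{Wa} for entropy and to~\cite{Ma} for the Hausdorff and packing dimensions $\dim_H$ and $\dim_P$. Let $\mu$ be an $S$-invariant probability measure. By the Shannon--McMillan--Breiman theorem, the limit
\[
\alpha_S(x)=\lim_{n\to\infty}\frac{-\log\mu(I_n(x))}{n\log\beta}
\]
exists $\mu$-a.e., and $\alpha_S(x)\log\beta$ is the entropy of the ergodic component of $x$. By Lemma~\ref{Lem:Cylinders}, $\alpha_S\le1$ a.e. Since at most $\beta^{nt}$ cylinders of order $n$ have measure at least $\beta^{-nt}$, we have
\begin{equation}
\label{Eq:Packing}
\dim_P\{x\colon\alpha_S(x)=\alpha\}\le\alpha .
\end{equation}

\begin{lemma}
\label{Lem:SameDimension}
If $\mu$ is invariant under $S$ and $T$, then $\alpha_S=\alpha_T$ $\mu$-a.e.
\end{lemma}

\begin{proof}
Let $m=\floor{n\log\beta/\log\gamma}$ and let $I'_m(x)$ be the cylinder of order $m$ for $T$ containing $x$. By Lemma~\ref{Lem:Cylinders}, each element of either partition meets $O(n)$ elements of the other. So the set where $\mu(I_n(x))/\mu(I'_m(x))\notin[n^{-3},n^3]$ has measure $O(n^{-2})$, and the Borel--Cantelli lemma applies.
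\end{proof}

The next lemma is a standard fact on measures of maximal entropy.

\begin{lemma}
\label{Lem:Maximal}
If $\mu$ is $S$-invariant and $\alpha_S=1$ $\mu$-a.e., then $\mu=\mu_S$.
\end{lemma}

\begin{proof}
The absolutely continuous and singular parts of $\mu$ are invariant, so it suffices to rule out a singular $\mu$. As $\mu(\{0\})=0$, there would be $\eta>0$ and a compact Lebesgue-null set $Z\subset[\eta,1)$ with $\mu(Z)\ge3/4$. The cylinders of order $n$ meeting $Z\cap S^{-n}Z$ have total measure at least $1/2$. They have length at least $\eta\beta^{-n}$ and lie in the $\beta^{-n}$-neighborhood of $Z$, so there are $o(\beta^n)$ of them. By Lemma~\ref{Lem:Cylinders}, the partition into cylinders of order $n$ then has entropy less than $n\log\beta$ for large $n$. This is impossible since $\mu$ has entropy $\log\beta$.
\end{proof}

\begin{theorem}[{\cite[Theorem~1.1]{OS}}]
\label{Thm:OS}
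Let $0<\alpha<1$ and $F\subset\R^2$. If the lines meeting $F$ in a set of Hausdorff dimension at least $\alpha$ form a family of Hausdorff dimension at least $1$, then $\dim_HF>2\alpha$.
\end{theorem}

\subsection{Lattices}

The determinant of a lattice in a Euclidean space is its covolume in its own span, with $\det\{0\}=1$. A lattice has finitely many sublattices of bounded determinant, and any two of its sublattices satisfy
\begin{equation}
\label{Eq:Submodular}
\det(L\cap L')\det(L+L')\le\det L\,\det L' .
\end{equation}
A lattice is \emph{stable} if it has determinant $1$ and all its sublattices have determinant at least $1$. The dual of a stable lattice is stable. For these facts, see~\cite{Gr,RS}. The following result combines~\cite[Theorem~6.7]{RS} with the slicing theorem of Klartag and Lehec~\cite{KL}; it is stated in this form in~\cite[Lemma~72]{RR}.

\begin{theorem}
\label{Thm:Covering}
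The covering radius of a stable lattice of rank $d$ is at most an absolute constant times $\sqrt d$.
\end{theorem}

\begin{corollary}
\label{Cor:Counting}
There is an absolute constant $C_0$ with the following property. If $\Gamma$ is a lattice of rank $d$ all of whose sublattices have determinant at least $1$, then $\Gamma$ has at most $\exp(C_0\rho\sqrt d)$ points of norm at most $\rho$, for every $\rho>0$.
\end{corollary}

\begin{proof}
Among the Euclidean norms which are bounded by the given one and for which the hypothesis holds, choose one minimizing $\det\Gamma$. By~\eqref{Eq:Submodular}, there is a largest sublattice $\Gamma'$ of determinant $1$, and the determinants of the sublattices not contained in $\Gamma'$ are bounded away from $1$. If $\Gamma'\ne\Gamma$, we could slightly contract the orthogonal complement of $\Gamma'$. So we may assume that $\Gamma$ is stable.

Let $\rho^*$ be the covering radius of the dual $\Gamma^*$. Its Voronoi cell has volume $1$, and for $x$ in this cell and $s>0$, pairing $y$ with $-y$ gives
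\[
\sum_{y\in\Gamma^*}e^{-\pi\|x+y\|^2/s^2}\ge e^{-\pi(\rho^*/s)^2}\sum_{y\in\Gamma^*}e^{-\pi\|y\|^2/s^2}.
\]
The integral of the left-hand side over the cell is $s^d$. By Poisson summation, it follows that $\sum_{y\in\Gamma}e^{-\pi s^2\|y\|^2}\le e^{\pi(\rho^*/s)^2}$. Taking $s^2=\rho^*/\rho$, we find at most $e^{2\pi\rho\rho^*}$ points of norm at most $\rho$, and Theorem~\ref{Thm:Covering} concludes.
\end{proof}

\section{Positive entropy and common invariant sets}
\label{Sec:Positive}

In this section, we first show that a measure of intermediate entropy for $S$ cannot be kept in a small set by the iterates of $T$. We then deduce the topological rigidity theorem. The use of conditional measures given the past follows~\cite{HS}, and the idea of viewing affine copies of a fractal as a planar parameter set also appears in~\cite{AHW}.

\begin{proposition}
\label{Pro:Intermediate}
Let $0<\alpha<1$ and let $\mu$ be an $S$-invariant probability measure with $\alpha_S=\alpha$ a.e. If $Z\subset(0,1]$ is compact and $\dim_PZ\le\alpha$, then $\inf_m\mu(T^{-m}Z)=0$.
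\end{proposition}

\begin{proof}
Let $(x_i)_{i\in\Z}$ be the stationary process with marginal $\mu$ and $x_{i+1}=S(x_i)$. Let $\nu_n$ be the conditional law of $x_0$ given $a(x_{-n}),\ldots,a(x_{-1})$. Almost surely, $\nu_n$ converges weakly to the conditional law $\nu$ of $x_0$ given all the past digits. As $\E\nu=\mu$, the measure $\nu$ is almost surely carried by $Z_1=\{\alpha_S=\alpha\}$.

The quantity $-\log\nu(I_k(x_0))$ is the $k$-th Birkhoff sum of the information function of the digit $a(x_0)$ given the past digits. So, as in the Shannon--McMillan--Breiman theorem, it is almost surely asymptotic to $k\alpha\log\beta$. By Lemma~\ref{Lem:Cylinders} and the mass distribution principle, almost surely every set of positive $\nu$-measure has Hausdorff dimension at least $\alpha$.

Suppose that $\mu(T^{-m}Z)\ge c>0$ for all $m$, and let $\eta=\min Z$. For $t\in[0,1]$ and a probability measure $\rho$ on $[0,1]$, set
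\[
\Phi(t,\rho)=\max_{|\theta|\le1}\rho\{x\colon tx+\theta\in Z\}.
\]
The function $\Phi$ is upper semicontinuous. Let $m,n$ be such that $t'=\gamma^m\beta^{-n}<1$. A branch of $T^m$ meeting $T^{-m}Z$ has length at least $\eta\gamma^{-m}\ge\eta\beta^{-n}$. Hence a branch $I$ of $S^n$ meets at most $2+1/\eta$ such branches, and on each intersection we have $T^m=t'S^n+\theta$ for a constant $\theta$. Since $\nu_n$ is distributed as the image under $S^n$ of $\mu$ conditioned on a $\mu$-random branch $I$, we get
\[
c\le\mu(T^{-m}Z)\le(2+1/\eta)\,\E\,\Phi(t',\nu_n).
\]
Any $t\in(0,1)$ is a limit of such ratios $t'$ with $n\to\infty$. By the reverse Fatou lemma, $\E\,\Phi(t,\nu)>0$ for all $t\in(0,1)$. By Fubini's theorem, there is a realization of $\nu$ having the properties above and such that $\Phi(t,\nu)>0$ for a set of $t$ of positive Lebesgue measure. For each such $t$, some line of slope $t$ meets $Z_1\times Z$ in a set of Hausdorff dimension at least $\alpha$. But $\dim_H(Z_1\times Z)\le2\alpha$ by~\eqref{Eq:Packing}, which contradicts Theorem~\ref{Thm:OS}.
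\end{proof}

\begin{theorem}
\label{Thm:Sets}
Every infinite set $X\subset[0,1)$ such that $S(X)\cup T(X)\subset X$ is dense in $[0,1)$.
\end{theorem}

\begin{proof}
A word of slope $g$ maps $x$ to $gx$ whenever $gx<1$. So $X$ is dense as soon as $0$ is an accumulation point of $X$. Suppose instead that $Z=\overline X\setminus\{0\}$ is contained in $[\eta,1]$ for some $\eta>0$.

Following Furstenberg, we first show that $\overline X-\overline X$ contains an interval. Assume that some sequence $x_j\in X$ increases strictly to a point $z$. For a word $w$ of slope $g$, the left limit $w(z^-)$ belongs to $Z$, so $w$ is affine on $(z-\eta/g,z)$. Thus $g(z-x_j)=w(z^-)-w(x_j)$ belongs to $\overline X-\overline X$ whenever it is less than $\eta$. If there is no such sequence, then there is $\eta'>0$ such that $X\cap(c-\eta',c)=\emptyset$ for all discontinuities $c$ of $S$ and $T$. Two points of $X$ at distance less than $\eta'$ then lie in the same branch of each map. Hence $g|x-x'|\in X-X$ whenever $x,x'\in X$, $g\in\Pi$ and $g|x-x'|<\eta'$. The claim follows in both cases, and therefore the upper box dimension of $X$ is at least $1/2$.

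Let $\Sigma$ be the closure of the set of digit sequences $(a(S^nx))_{n\ge0}$ with $x\in X$, and write the topological entropy of this subshift as $\alpha\log\beta$. The upper box dimension of $X$ is at most $\alpha$, so $\alpha\ge1/2$ and $\dim_PZ\le\alpha$. An ergodic measure of maximal entropy on $\Sigma$ is non-atomic, and all but countably many elements of $\Sigma$ are digit sequences of points of $Z$. We thus obtain a non-atomic ergodic $S$-invariant measure $\mu$ on $Z$ with $\alpha_S=\alpha$ a.e. Since $T^m$ maps all but finitely many points of $Z$ into $Z$, we have $\mu(T^{-m}Z)=1$ for all $m$. By Proposition~\ref{Pro:Intermediate}, $\alpha=1$, and so $\mu=\mu_S$ by Lemma~\ref{Lem:Maximal}. This is absurd, as $\mu_S$ has a non-increasing density while $\mu([0,\eta))=0$.
\end{proof}

\begin{corollary}
\label{Cor:Support}
A non-atomic probability measure $\mu$ invariant under $S$ and $T$ gives positive measure to every non-empty open subinterval of $[0,1)$.
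\end{corollary}

\begin{proof}
The set of $x$ such that $\mu([x,x+\varepsilon))>0$ for all $\varepsilon>0$ has full measure and is mapped into itself by $S$ and $T$. So Theorem~\ref{Thm:Sets} applies to it.
\end{proof}

\section{Arithmetic consequences of zero entropy}
\label{Sec:Zero}

\emph{In this section and in Section~\ref{Sec:Clusters}, we suppose that $\mu$ is a non-atomic probability measure which is invariant and has zero entropy under both $S$ and $T$.} The digit partitions are one-sided generators, so $S$ and $T$ restrict to bijections of a Borel set $X_0$ of full measure. Moreover, if $x$ has law $\mu$, then the Shannon entropy of $\floor{Rx}$ satisfies
\begin{equation}
\label{Eq:Zero}
H(\floor{Rx})=o(\log R)\qquad(R\to\infty),
\end{equation}
since a cylinder of order $\lceil\log_\beta R\rceil$ carries at most two values of $\floor{Rx}$.

We consider the conjugates $S_j=T^jST^{-j}$ on $X_0$, for $0\le j\le J$, where $J=|A|$. They all preserve $\mu$ and have slope $\beta$. First, we encode their digits by polynomials. Second, we show that the polynomials obtained by composing these maps at random have positive entropy. Third, we attach a family of lattices to these polynomials. Finally, we compare these facts with~\eqref{Eq:Zero}.

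\subsection{Formal digits}

Write $T^j(x)=\gamma^jx-b_j(x)$, and let $B_j$ be the digit set of $T^j$, with $B_0=\{0\}$. For $x\in X_0$ and $z=T^j(x)$, we have
\begin{equation}
\label{Eq:Conjugate}
S_j(z)=\beta z-\big(\gamma^ja(x)+b_j(Sx)-\beta b_j(x)\big).
\end{equation}
Let $\Z^r$ be the free abelian group with basis $e_{j,a}$, $e'_{j,b}$, where $0\le j\le J$, $a\in A\setminus\{0\}$ and $b\in B_j\setminus\{0\}$. We put $e_{j,0}=e'_{j,0}=0$ and take $e_{0,1}$ as the first basis vector. Define $v\in\R^r$ by
\[
v\cdot e_{j,a}=\gamma^ja,\qquad v\cdot e'_{j,b}=b .
\]
Thus $v_1=1$, and $\gamma$ and all nonzero digits of $S$ and $T$ are entries of $v$. We work with Laurent series $P=\sum_{i\le d}c_iu^i$ having bounded coefficients $c_i\in\Z^r$, and we set $\ell(P)=v\cdot P(\beta)$. Still with $z=T^j(x)$, let
\begin{align*}
D_j(z)&=e_{j,a(x)}+e'_{j,b_j(Sx)}-u\,e'_{j,b_j(x)},\\
Y_j(x)&=\sum_{k\ge1}e_{j,a(S^{k-1}x)}\,u^{-k},\\
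E_j(x)&=Y_0(T^jx)+e'_{j,b_j(x)}-Y_j(x),\\
\Delta_j(z)&=Y_0(S_jz)-uY_0(z)+D_j(z).
\end{align*}
The series $Y_j(x)$ and $E_j(x)$ are defined for all $x\in[0,1)$. We have $\ell(Y_j(x))=\gamma^jx$ and $Y_j(Sx)=uY_j(x)-e_{j,a(x)}$. Together with~\eqref{Eq:Conjugate}, this gives
\begin{equation}
\label{Eq:Defect}
\begin{gathered}
S_j(z)=\beta z-\ell(D_j(z)),\qquad \Delta_j(z)=E_j(Sx)-uE_j(x),\\
\ell(E_j(x))=\ell(\Delta_j(z))=0,\qquad\Delta_0=0 .
\end{gathered}
\end{equation}

We will detect the series $\Delta_j$ by two kinds of \emph{test maps}.
\begin{itemize}
\item A test map of the \emph{first kind} is $\psi(P)=\xi\cdot P(\beta)+\tau\,v\cdot P'(\beta)$, where $(\xi,\tau)\in\R^r\times\R$ is a unit vector with $\xi_1=0$, and $P'$ is the derivative in $u$. We put $\Bbbk=\R$ and $\lambda=\beta$.
\item Suppose that $K=\Q(\beta)$ is a number field and that $v\in K^r$. Let $\Bbbk$ be $\C$ or a $p$-adic field, and let $\sigma\colon K\to\Bbbk$ be an embedding, other than the inclusion $K\subset\C$, such that $|\sigma(\beta)|>1$. With $\lambda=\sigma(\beta)$, $\xi=\sigma(v)$ and $\tau=0$, the map $\psi(P)=\xi\cdot P(\lambda)$ is a test map of the \emph{second kind}.
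\end{itemize}
In both cases, $|\lambda|>1$ and $\psi(uP)=\lambda\psi(P)+\tau\ell(P)$, where terms containing $\tau$ are omitted when $\tau=0$.

\begin{lemma}
\label{Lem:Nondegenerate}
For every test map $\psi$, there is $j\le J$ such that $\psi(\Delta_j)\ne0$ on a set of positive $\mu$-measure.
\end{lemma}

\begin{proof}
Suppose not. By~\eqref{Eq:Defect}, $\psi(E_j(Sx))=\lambda\psi(E_j(x))$ a.e. As $\psi(E_j)$ is bounded, it vanishes a.e. It is also right-continuous, so it vanishes everywhere by Corollary~\ref{Cor:Support}.

Let $y_j=\psi(Y_j)$. For $0\le x<1/\beta$ we have
\begin{equation}
\label{Eq:Scaling}
y_j(\beta x)=\lambda y_j(x)+\tau\gamma^jx ,
\end{equation}
and we use this equation to extend $y_j$ to a right-continuous function on $[0,\infty)$. Since $\psi(E_j)=0$, we have $y_j(x)=y_0(\gamma^jx)$ near $0$. Both sides satisfy~\eqref{Eq:Scaling}, so this holds for all $x\ge0$.

On $[0,1)$, each $y_j$ is a linear combination of the $|A|-1$ functions $\sum_{k\colon a(S^{k-1}x)=a}\lambda^{-k}$, for $a\in A\setminus\{0\}$, and, if $\tau\neq0$, of the function $\sum_kk\,a(S^{k-1}x)\beta^{-k}$. As $J=|A|$, some non-trivial combination $y=\sum_{j=0}^Jc_jy_j$ vanishes on $[0,1)$. It satisfies $y(\beta x)=\lambda y(x)+\tau'x$ for a constant $\tau'$, so $\tau'=0$ and $y$ vanishes on $[0,\infty)$. Hence the functions $x\mapsto y_0(\gamma^jx)$, $j\in\Z$, together with $x\mapsto x$ if $\tau\ne0$, span a finite-dimensional space $\mathcal Y$ over $\Bbbk$.

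This space is invariant under the dilations of the variable by $\beta^{\pm1}$ and $\gamma^{\pm1}$, which generate a dense subgroup of $\R_{>0}$. Its elements are right-continuous and it is closed under pointwise limits, so it is invariant under all dilations. The resulting homomorphism $\R_{>0}\to\mathrm{GL}(\mathcal Y)$ is right-continuous, hence continuous. If $\Bbbk$ is $p$-adic, it is trivial by connectedness, and then $y_0=0$ by~\eqref{Eq:Scaling}.

If $\Bbbk$ is $\R$ or $\C$, the homomorphism is real-analytic, and so is $y_0$ on $(0,\infty)$. Since $1\in A$, a comparison of digits shows that
\begin{equation}
\label{Eq:Translation}
y_0(1/\beta+x)=y_0(1/\beta)+y_0(x)\qquad\text{for all small }x\ge0 .
\end{equation}
So $y_0$ is given near $0$ by a convergent power series without constant term. If $\tau\ne0$, then $\lambda=\beta$ and the linear terms in~\eqref{Eq:Scaling} disagree. Thus $\tau=0$, and~\eqref{Eq:Scaling} shows that either $y_0=0$, or $y_0(x)=cx^i$ with $c\ne0$, $i\ge1$ and $\lambda=\beta^i$. In the latter case, $i=1$ by~\eqref{Eq:Translation}.

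We have shown that $\tau=0$, and that either $y_0=0$, or $y_0(x)=cx$ with $\Bbbk\subset\C$ and $\lambda=\beta$. Note that $y_0(1/\beta)=\xi_1/\lambda$. For a test map of the second kind, $\xi_1=1$, so $\sigma$ would be the inclusion. For a test map of the first kind, $\xi_1=0$, so $y_j=0$ for all $j$. This gives $\xi\cdot e_{j,a}=0$, and then $\psi(E_j)=0$ gives $\xi\cdot e'_{j,b}=0$. Hence $(\xi,\tau)=0$, a contradiction.
\end{proof}

\subsection{A random orbit}
\label{Sec:Orbit}

Fix $m\ge1$. Let $x_0\in X_0$ have law $\mu$. Let $j_0,j_m,j_{2m},\ldots$ be uniformly distributed in $\{0,\ldots,J\}$, independent of each other and of $x_0$, and put $j_i=0$ if $m$ does not divide $i$. Define
\[
x_{i+1}=S_{j_i}(x_i),\qquad P_n=\sum_{i=0}^{mn-1}u^{mn-1-i}D_{j_i}(x_i).
\]
Each $x_i$ has law $\mu$. The polynomial $P_n\in\Z[u]^r$ has degree at most $mn$, and its coefficients have entries in $\{-1,0,1\}$. By telescoping,
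\begin{gather}
\ell(P_n)=\beta^{mn}x_0-x_{mn},\label{Eq:Value}\\
P_n=u^{mn}Y_0(x_0)-Y_0(x_{mn})+\sum_{i=0}^{mn-1}u^{mn-1-i}\Delta_{j_i}(x_i).\label{Eq:Telescope}
\end{gather}

\begin{lemma}
\label{Lem:Decoding}
Let $\Psi$ be either the set of all test maps of the first kind, or a single test map of the second kind. There exist $m\ge1$ and $h>0$ with the following property. Let $n\ge1$, $\psi\in\Psi$, and let $Q$ be a finite-valued measurable function of $(x_0,j_0,\ldots,j_{mn-1})$ with $H(Q\mid x_0)<hn$. Then there are two realizations with the same $x_0$ and the same $Q$ whose polynomials satisfy $|\psi(P_n-\widetilde P_n)|>1$.
\end{lemma}

\begin{proof}
Let $M$ be a common bound for $|\psi(Y_0)|$ and $|\psi(\Delta_j)|$, for all $\psi\in\Psi$ and all $j$. By Lemma~\ref{Lem:Nondegenerate} and compactness of $\Psi$, there is $c>0$ such that $\int\max_j|\psi(\Delta_j)|\,d\mu\ge2c$ for all $\psi\in\Psi$. So the set $W_\psi$ where this maximum exceeds $c$ has measure at least $c/M$. Choose $m$ so large that $2M/(|\lambda|^m-1)<c/2$ and $|\lambda|^{m-1}c/2>2M+1$, and put $h=(c/M)\log(1+1/J)$.

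Suppose that no such pair of realizations exists. Let $i<mn$ be a multiple of $m$, and fix $x_0,j_0,\ldots,j_{i-1}$. These determine $x_i$. If $x_i\in W_\psi$, pick $j$ with $|\psi(\Delta_j(x_i))|>c$. Consider two continuations, one with $j_i=0$ and the other with $j_i=j$. By~\eqref{Eq:Telescope}, and since $\psi(u^k\Delta_j)=\lambda^k\psi(\Delta_j)$, they satisfy
\[
|\psi(P_n-\widetilde P_n)|\ge|\lambda|^{mn-1-i}\Big(c-\frac{2M}{|\lambda|^m-1}\Big)-2M>1 .
\]
So they have different values of $Q$. Hence, once $Q$ is known, at most $J$ of the $J+1$ values of $j_i$ remain possible. The mutual information of $j_i$ and $Q$ given $x_0,j_0,\ldots,j_{i-1}$ is thus at least $h$. Summing over the $n$ values of $i$, we get $H(Q\mid x_0)\ge hn$, a contradiction.
\end{proof}

\subsection{Dense sublattices}

Let $\Lambda_N\simeq\Z^{rN}$ be the lattice of all $P\in\Z[u]^r$ of degree less than $N$, and let $\|P\|$ be the Euclidean norm of the list of coefficients. For $R\ge0$, let $\det_R$ denote the determinant with respect to the norm
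\[
\|P\|_R=\big(\|P\|^2+R^2\ell(P)^2\big)^{1/2}.
\]
If $\|\ell\|_L$ is the norm of $\ell$ on the real span of a sublattice $L$, with respect to $\|\cdot\|$, then
\begin{equation}
\label{Eq:Determinant}
\det\nolimits_RL=\big(1+R^2\|\ell\|_L^2\big)^{1/2}\det\nolimits_0L,\qquad\det\nolimits_0L\ge1 .
\end{equation}
Fix $\kappa>0$ and set $\varphi_R(L)=\log\det_RL-\kappa\rk L$. By~\eqref{Eq:Submodular}, the sum of two sublattices of $\Lambda_N$ minimizing $\varphi_R$ is again a minimizer. We let $L(N,R)$ be the largest minimizer. It is a primitive sublattice, and a term of the canonical filtration of~\cite{Gr}.

\begin{lemma}
\label{Lem:Lattice}
Let $N\ge1$ and $R>0$.
\begin{enumerate}
\item Every $P$ in the real span of $L(N,R)$ satisfies $|\ell(P)|\le R^{-1}e^{\kappa rN}\|P\|$.
\item If $i\ge0$, $N'\ge N+i$ and $R'\le R\beta^{-i}$, then $u^iL(N,R)\subset L(N',R')$.
\item The vectors $P\in\Lambda_N$ with $\|P\|_R\le3\sqrt{rN}$ lie in at most $\exp(3C_0e^{-\kappa}rN)$ cosets of $L(N,R)$.
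\end{enumerate}
\end{lemma}

\begin{proof}
Since $\varphi_R(L(N,R))\le\varphi_R(\{0\})=0$, the first item follows from~\eqref{Eq:Determinant}.

For the second item, put $R_1=R\beta^{-i}$, $L=u^iL(N,R)$ and $L'=L(N',R')$. As $\|u^iP\|_{R_1}=\|P\|_R$, the lattice $L$ minimizes $\varphi_{R_1}$ among the sublattices of $u^i\Lambda_N$. By~\eqref{Eq:Determinant}, the function $\varphi_{R_1}-\varphi_{R'}$ is non-decreasing with respect to inclusion. Using~\eqref{Eq:Submodular}, we obtain
\[
\varphi_{R'}(L+L')-\varphi_{R'}(L')\le\varphi_{R'}(L)-\varphi_{R'}(L\cap L')\le\varphi_{R_1}(L)-\varphi_{R_1}(L\cap L')\le0 .
\]
So $L+L'$ is a minimizer of $\varphi_{R'}$ in $\Lambda_{N'}$, and $L\subset L'$.

Finally, identify $\Lambda_N/L(N,R)$ with the $\|\cdot\|_R$-orthogonal projection of $\Lambda_N$ along the span of $L(N,R)$. By minimality, each of its sublattices of rank $d$ has determinant at least $e^{\kappa d}$. The third item follows by applying Corollary~\ref{Cor:Counting} to this quotient scaled by $e^{-\kappa}$.
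\end{proof}

\subsection{Algebraicity of the bases}

In the next proof, we compare algebraic approximations at consecutive scales, a strategy used for self-similar measures by Varj\'u~\cite{Va} and Rapaport~\cite{Ra}. Here the comparison is carried out inside the lattices $L(N,R)$. We also use Liouville's inequality in the following form. If $\beta$ is algebraic and $\xi$ is a fixed vector over $\Q(\beta)$, then for any vector $F$ of integer polynomials with degree $O(n)$ and coefficients $e^{O(n)}$, either $\xi\cdot F(\beta)=0$ or $|\xi\cdot F(\beta)|\ge e^{-O(n)}$.

\begin{proposition}
\label{Pro:Algebraic}
The number $\beta$ is algebraic and $v\in\Q(\beta)^r$.
\end{proposition}

\begin{proof}
Let $m$ and $h$ be given by Lemma~\ref{Lem:Decoding} for the test maps of the first kind, and choose $\kappa$ such that $3C_0e^{-\kappa}r(m+1)<h/2$. Let $C$ be a large constant and let $n$ be large in terms of $C$. All constants implied by $O(n)$ below are independent of $C$. Put $N=mn+1$, $R=e^{Cn}$ and $L_n=L(N,R)$. Let $V_n$ be the set of elements of $L_n$ whose coefficients have entries in $[-2,2]$. By Lemma~\ref{Lem:Lattice},
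\begin{equation}
\label{Eq:Tiny}
|\ell(P)|\le e^{-Cn+O(n)}\qquad\text{for all }P\in V_n .
\end{equation}

Let $Q$ be the class of $P_n$ modulo $L_n$. By~\eqref{Eq:Value}, two realizations with the same $x_0$ and the same $\floor{Rx_{mn}}$ satisfy $\|P_n-\widetilde P_n\|_R\le3\sqrt{rN}$. Therefore Lemma~\ref{Lem:Lattice} and~\eqref{Eq:Zero} yield
\[
H(Q\mid x_0)\le H(\floor{Rx_{mn}})+hn/2<hn .
\]
By Lemma~\ref{Lem:Decoding},
\begin{equation}
\label{Eq:Transversal}
\text{for every test map $\psi$ of the first kind, there is $P\in V_n$ with $|\psi(P)|>1$.}
\end{equation}

Let $\nabla P\in\R^r$ be the vector obtained from $P(\beta)$ by replacing its first entry with $v\cdot P'(\beta)$. By~\eqref{Eq:Transversal}, we can successively choose $P^{(1)},\ldots,P^{(r)}\in V_n$ such that each $\nabla P^{(k)}$ is at distance more than $1$ from the span of the previous ones. So $|\det(\nabla P^{(1)},\ldots,\nabla P^{(r)})|>1$. Consider the polynomial
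\[
F_n=\det(P^{(1)},\ldots,P^{(r)})\in\Z[u],
\]
which has degree $O(n)$ and coefficients $e^{O(n)}$. Since $v_1=1$, the first row of this determinant may be replaced by the row $(v\cdot P^{(k)}(u))_k$. Evaluating and differentiating at $\beta$, we get from~\eqref{Eq:Tiny} that
\[
|F_n(\beta)|\le e^{-Cn+O(n)},\qquad|F_n'(\beta)|\ge1/2 .
\]

Let $\zeta_n$ be a complex root of $F_n$ closest to $\beta$. Then $|\beta-\zeta_n|\le\deg F_n\cdot|F_n(\beta)/F_n'(\beta)|$, which tends to $0$. Let $c$ be the leading coefficient of $F_n$, and let $\prod'$ denote a product over the remaining roots, with multiplicities. Expanding $F_n'(\beta)$ gives $|c|\prod'|\beta-\zeta|\ge|F_n'(\beta)|/\deg F_n$, while Landau's bound on the Mahler measure gives $|c|\prod'(\beta+|\zeta|)\le e^{O(n)}$. Each ratio $|\beta-\zeta|/(\beta+|\zeta|)$ is at most $1$. Hence every monic divisor $G$ of $F_n$ with $G(\zeta_n)\ne0$ satisfies
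\begin{equation}
\label{Eq:Divisor}
\frac{|G(\beta)|}{\|G\|}\ge{\prod}'\,\frac{|\beta-\zeta|}{\beta+|\zeta|}\ge e^{-O(n)} .
\end{equation}

Now let $G\in\Q[u]$ be the monic greatest common divisor of $F_n$ and $F_{n+1}$. By Cramer's rule and B\'ezout's identity, $G\,e_{0,1}$ is a rational linear combination of vectors $u^iP$ with $P\in L_n\cup L_{n+1}$ and $0\le i\le O(n)$. By the second item of Lemma~\ref{Lem:Lattice}, all these vectors belong to a single lattice $L(N',R')$ with $N'=O(n)$ and $R'=e^{Cn-O(n)}$. By the first item,
\[
|G(\beta)|=|\ell(G\,e_{0,1})|\le e^{-Cn+O(n)}\|G\| .
\]
If $C$ is large enough, then~\eqref{Eq:Divisor} for $n$ and $n+1$ forces $G(\zeta_n)=G(\zeta_{n+1})=0$. So both $\zeta_n$ and $\zeta_{n+1}$ are common roots of $F_n$ and $F_{n+1}$, and $|\beta-\zeta_n|=|\beta-\zeta_{n+1}|$. This sequence of distances is eventually constant and tends to $0$. Thus $\beta=\zeta_n$ is algebraic.

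Let $K=\Q(\beta)$, and let $U_n\subset K^r$ be the span of the vectors $P(\beta)$ with $P\in V_n$. By~\eqref{Eq:Transversal} with $\tau=0$, the space $U_n$ projects onto the last $r-1$ coordinates. As above, the determinant of any $r$ elements of $V_n\cup V_{n+1}$ is at most $e^{-Cn+O(n)}$ at $\beta$. Increasing $C$ if necessary, it vanishes there by Liouville's inequality. So for all large $n$, $U_n$ is one and the same hyperplane, with a normal vector $v'\in K^r$ such that $v'_1=1$. If $v\ne v'$, then $\psi(P)=(v-v')\cdot P(\beta)/\|v-v'\|$ is a test map of the first kind, and it equals $\ell(P)/\|v-v'\|$ on $V_n$. This contradicts~\eqref{Eq:Tiny} and~\eqref{Eq:Transversal}. Hence $v=v'\in K^r$.
\end{proof}

\begin{proposition}
\label{Pro:Pisot}
The slopes $\beta$ and $\gamma$ are algebraic integers generating the same field $K$, which contains the digits of $S$ and $T$. Moreover, $|\sigma(\beta\gamma)|<1$ for every embedding $\sigma\colon K\to\C$ other than the inclusion.
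\end{proposition}

\begin{proof}
By Proposition~\ref{Pro:Algebraic}, $K=\Q(\beta)$ is a number field containing $\gamma$ and the digits. Suppose that there is a test map $\psi$ of the second kind, associated with an embedding $\sigma$. Take $m$ and $h$ as in Lemma~\ref{Lem:Decoding}, and let $Q=\floor{e^{Cn}x_{mn}}$ with $C$ large. Then $H(Q\mid x_0)=o(n)$ by~\eqref{Eq:Zero}. Two realizations with the same $x_0$ and the same $Q$ satisfy $|\ell(P_n-\widetilde P_n)|<e^{-Cn}$, hence $\ell(P_n-\widetilde P_n)=0$ by Liouville's inequality. As $\psi=\sigma\circ\ell$ on polynomials, this contradicts Lemma~\ref{Lem:Decoding}.

So there is no such test map. This means that $\beta$ is an algebraic integer and that $|\sigma(\beta)|\le1$ for all complex embeddings $\sigma$ other than the inclusion. Exchanging the roles of $S$ and $T$, we get $K=\Q(\gamma)$ and the same properties for $\gamma$.

It remains to exclude that $|\sigma(\beta)|=|\sigma(\gamma)|=1$ for some $\sigma$. In this case, complex conjugation would induce through $\sigma$ an involution $\iota$ of $K$ with $\iota(\beta)=1/\beta$ and $\iota(\gamma)=1/\gamma$. Then $\beta$ and $\gamma$ would be units, and they would have modulus $1$ under every embedding except the inclusion and $\iota$. The infinitely many units $\beta^m\gamma^n\in[1,2]$, with $m,n\in\Z$, would all have their conjugates bounded by $2$, which is impossible.
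\end{proof}

\section{Commutation}
\label{Sec:Commutation}

\subsection{Zero entropy forces commutation}
\label{Sec:Clusters}

We keep the assumptions of Section~\ref{Sec:Zero}. For $x\in[0,1)$ and $m,n\in\N$, we call the finite set
\[
\Omega_{m,n}(x)=\{w(x)\colon w\text{ is a word of type }(m,n)\}
\]
a \emph{cluster}. A word maps each cluster into a cluster. If $w$ and $w'$ have the same type, then $w-w'$ is a right-continuous step function.

\begin{lemma}
\label{Lem:Clusters}
Every word is injective on every cluster, and the cardinalities of the clusters are bounded.
\end{lemma}

\begin{proof}
Let $w,w'$ have the same type. The set of $x$ such that $w(x)\ne w'(x)$ and $Sw(x)=Sw'(x)$ is a finite union of half-open intervals. It is disjoint from $X_0$, so it is empty by Corollary~\ref{Cor:Support}. The same holds for $T$, and the first claim follows.

By Proposition~\ref{Pro:Pisot}, there is an integer $q\ge1$ such that all differences of points in a same cluster belong to $q^{-1}\mathcal O_K$. For two such points $z,z'$, let $t_i=(ST)^i(z)-(ST)^i(z')$. Then $|t_i|<1$, and $t_{i+1}-\beta\gamma t_i$ belongs to a fixed finite subset of $K$. Since $|\sigma(\beta\gamma)|<1$ for all embeddings other than the inclusion, all conjugates of $t_i$ are eventually bounded by a constant depending only on $S$ and $T$. So $t_i$ eventually lies in a fixed finite set. As $(ST)^i$ is injective on clusters, the second claim follows.
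\end{proof}

\begin{proposition}
\label{Pro:Commute}
Under the assumptions of Section~\ref{Sec:Zero}, we have $ST=TS$.
\end{proposition}

\begin{proof}
Let $\Omega_{m,n}(x)$ be a cluster of maximal cardinality $k$. Then $\Omega_{m,n}(x')$ has $k$ elements for all $x'$ in some interval $[x,x+\varepsilon)$. Fix a word $w_0$ of type $(m,n)$. For large $i$, this interval contains the left endpoint $x'$ of a branch of $S^iw_0$. By Lemma~\ref{Lem:Clusters}, the cluster $\Omega=\Omega_{m+i,n}(x')$ has $k$ elements, and it contains $0$. Moving $x'$ to the right, we find $\eta>0$ such that $\Omega+s$ is a cluster for all $s\in[0,\eta)$.

Let $w,w'$ be any two words of the same type. The sets $w(\Omega+s)$ and $w'(\Omega+s)$ have $k$ elements and lie in the same cluster, so they are equal. Hence there is a unique permutation $\pi_s$ of $\Omega$ such that
\[
w(\omega+s)=w'(\pi_s(\omega)+s)\qquad\text{for all }\omega\in\Omega .
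\]
The map $s\mapsto\pi_s$ is a right-continuous step function on $[0,\eta)$. We claim that it is constant. Let $s_0\in(0,\eta)$ and let $\pi$ be its value just to the left of $s_0$. The functions $s\mapsto w(\omega+s)$ and $s\mapsto w'(\pi(\omega)+s)$ have a common left limit $c_\omega$ at $s_0$. The numbers $c_\omega$ are positive, and they are pairwise distinct since all these functions have the same slope. At $s_0$, each of the two functions takes either the value $c_\omega$ or the value $0$. The first takes the value $c_\omega$ exactly when $c_\omega\in w(\Omega+s_0)$, and the second exactly when $c_\omega\in w'(\Omega+s_0)$. These sets are equal, so $\pi_{s_0}=\pi$, which proves the claim.

Since $w(0)=w'(0)=0$, we have $\pi_0(0)=0$. Therefore $w=w'$ on $[0,\eta)$. Take $w=STS^j$ and $w'=TSS^j$ with $\beta^{-j}<\eta$. As $S^j$ maps $[0,\beta^{-j})$ onto $[0,1)$, we conclude that $ST=TS$.
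\end{proof}

\subsection{Commuting pairs}

We now drop the assumptions of Section~\ref{Sec:Zero}. The following proof uses overlapping local periods, as in Krebs's proof of Cobham's theorem~\cite{Kr}.

\begin{proposition}
\label{Pro:Integer}
If $ST=TS$, then $\beta$ and $\gamma$ are integers. Moreover, there are $P>0$ and a surjective piecewise translation $f\colon\R/P\Z\to[0,1)$, with finitely many pieces, such that $f(\beta s)=S(f(s))$ and $f(\gamma s)=T(f(s))$.
\end{proposition}

\begin{proof}
For $s\ge0$, let $f(s)=S^n(\beta^{-n}s)$, which does not depend on $n$ as soon as $\beta^n>s$. On each bounded interval, $f$ is a piecewise translation with finitely many zeros, and $f(s)=s$ on $[0,1)$. We have $f(\beta s)=S(f(s))$, and commutation gives $f(\gamma s)=T(f(s))$. Since $1\in A$, there is $\eta>0$ such that $f(1+s)=f(s)$ for $0\le s<\eta$. Applying words, we get
\begin{equation}
\label{Eq:Period}
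f(g+s)=f(s)\qquad\text{for all }g\in\Pi\text{ and }0\le s<\eta g .
\end{equation}

Let $g_0<g_1<\cdots$ be the elements of $\Pi$ and let $W_k=[0,\eta g_k)$. By~\eqref{Eq:Period}, the number $g_{k+1}-g_k=o(g_k)$ is a period of the restriction of $f$ to $W_k$, for large $k$. Periods are zeros of $f$, so this restriction has a least period $p_k=o(g_k)$. If $p<p'$ are periods on an interval of length at least $p+p'$, then so is $p'-p$. Hence $p_{k+1}$, which is also a period on $W_k$, is a multiple of $p_k$ for large $k$. As $W_k$ contains $[0,p_k+p_{k+1})$, it follows that $p_k$ is a period on $W_{k+1}$, and so $p_{k+1}=p_k$.

Thus $f$ is periodic on $[0,\infty)$, with a least period $P$. By~\eqref{Eq:Period}, every large $g\in\Pi$ is a period of $f$, hence lies in $P\Z$. In particular, $\beta^n/P\in\Z$ for all large $n$, which forces $\beta$ to be an integer. The same holds for $\gamma$.
\end{proof}

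\begin{example}
Commuting pairs need not have integer digits. The alternate bases $(2,\frac32)$ and $(4,\frac32)$ give $S=T_{3/2}T_2$ and $T=T_{3/2}T_4$, of slopes $3$ and $6$. Since $T_2T_{3/2}=T_3$ and $T_4T_{3/2}=T_6$, we have $ST=TS=T_{3/2}T_{12}$.
\end{example}

\section{Classification of the common invariant measures}
\label{Sec:Classification}

We can now prove the main result.

\begin{theorem}
\label{Thm:Main}
Let $S$ and $T$ be greedy maps with multiplicatively independent slopes, for instance the compositions associated with two real or alternate bases with multiplicatively independent products. Suppose that $ST\ne TS$, which is always the case if one of the slopes is not an integer. Then every non-atomic Borel probability measure invariant under $S$ and $T$ is equal to both $\mu_S$ and $\mu_T$.
\end{theorem}

\begin{proof}
The assertion about the slopes is Proposition~\ref{Pro:Integer}. Let $\mu$ be as in the statement. By Lemma~\ref{Lem:SameDimension}, the function $\alpha_S=\alpha_T$ is a.e.\ invariant under both maps. Disintegrating $\mu$ over its values, we obtain probability measures $\mu^{\alpha}$ which are invariant under $S$ and $T$, and whose ergodic components have entropy $\alpha\log\beta$ under $S$ and $\alpha\log\gamma$ under $T$.

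If $0<\alpha<1$, then~\eqref{Eq:Packing} provides a compact set $Z\subset(0,1)$ with $\dim_PZ\le\alpha$ and $\mu^\alpha(Z)>0$. As $\mu^\alpha(T^{-m}Z)=\mu^\alpha(Z)$ for all $m$, this contradicts Proposition~\ref{Pro:Intermediate}. If the set $\{\alpha_S=0\}$ had positive measure, then the normalized restriction of $\mu$ to it would satisfy the assumptions of Section~\ref{Sec:Zero}, and Proposition~\ref{Pro:Commute} would give $ST=TS$. Hence $\alpha_S=\alpha_T=1$ a.e., and $\mu=\mu_S=\mu_T$ by Lemma~\ref{Lem:Maximal}.
\end{proof}

\begin{remark}
If $ST=TS$, then the conclusion of Theorem~\ref{Thm:Main} is equivalent to Furstenberg's conjecture for the integers $\beta$ and $\gamma$. Indeed, the map $f$ of Proposition~\ref{Pro:Integer} sends a non-atomic singular measure invariant under both multiplications to a non-atomic singular measure invariant under $S$ and $T$. Conversely, the lifts by $f$ of a measure of the latter kind are non-atomic and singular, and they form a non-empty compact convex set preserved by the two multiplications. By the Markov--Kakutani theorem, one of them is invariant under both.
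\end{remark}

For real bases, the equality $\mu_\beta=\mu_\gamma$ is understood. By~\cite[Theorem~1.1]{HW}, see also~\cite{BY}, it holds for distinct non-integers $\beta,\gamma$ if and only if
\begin{equation}
\label{Eq:Exception}
\{\beta,\gamma\}=\{\theta,\theta+1\},\quad\text{where }\theta>1\text{ and }\theta^2=q\theta+p\text{ for some integers }1\le p\le q .
\end{equation}
It fails when exactly one base is an integer, since $T_\beta$ preserves the Lebesgue measure only for integer $\beta$.

\begin{corollary}
\label{Cor:Real}
Let $\beta,\gamma>1$ be multiplicatively independent real numbers, not both integers. The probability measures invariant under $T_\beta$ and $T_\gamma$ are exactly the countable convex combinations of the uniform measures on finite sets permuted by both maps and, in the case~\eqref{Eq:Exception} only, of $\mu_\beta$.
\end{corollary}

\begin{proof}
The atomic part of an invariant measure is invariant. It is carried by periodic orbits, along which the mass is constant. So for a common invariant measure, the atoms of any given mass form a finite set permuted by both maps. The non-atomic part is described by Theorem~\ref{Thm:Main}.
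\end{proof}

Finite sets other than $\{0\}$ do occur. For example, $1/(\beta-1)$ is fixed by $T_\beta$ and $T_{2\beta-1}$ for every $\beta>2$. For most pairs, however, they are absent.

\begin{corollary}
Let $\beta,\gamma>1$. Suppose that exactly one of them is transcendental, or that they are algebraically independent. Then the Dirac mass at $0$ is the only probability measure invariant under $T_\beta$ and $T_\gamma$, and every $x\in(0,1)$ has a dense orbit under the semigroup generated by these two maps.
\end{corollary}

\begin{proof}
The bases are multiplicatively independent and do not satisfy~\eqref{Eq:Exception}. By Corollary~\ref{Cor:Real} and Theorem~\ref{Thm:Sets}, it suffices to show that no $x\in(0,1)$ has a finite orbit. Such an $x$ would satisfy $x\beta^k(\beta^n-1)=F(\beta)$ for some $k\ge0$, $n\ge1$ and $F\in\Z[u]$ of degree less than $k+n$. So $x\in\Q(\beta)$ and $\beta$ is algebraic over $\Q(x)$, and the same holds for $\gamma$. Then $\beta$ and $\gamma$ are either both algebraic, or both transcendental and algebraically dependent, contrary to the assumption.
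\end{proof}

\end{document}
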